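\documentclass[11pt,reqno]{amsproc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\de}{\mathrm{d}}
\newcommand{\p}{\partial}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\tu}{\tilde u}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\title[]{Ergodicity of randomly stirred compressible fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider one dimensional barotropic fluids, with constant or degenerate viscosity, driven by a white-in-time force of arbitrary strength. The class contains the compressible Navier-Stokes equations and the viscous shallow water equations. We construct a statistically steady state carried by smooth flows without vacuum. Under a bracket condition, which is satisfied when a single Fourier mode is forced, we show that this state is unique and attracts every solution. In particular, the long time average of the maximal density converges almost surely to a constant which does not depend on the data. The proof rests on a balance law for the active potential, which shows that every fluid particle is compressed at a definite mean rate.
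\end{abstract}

\maketitle

\section{Introduction}

We study the long time statistics of a viscous compressible fluid of unit mass which fills the interval $(0,1)$ and is stirred at random:
\begin{align}
&\p_t\rho+\p_x(\rho u)=0,\label{mass}\\
&\p_t(\rho u)+\p_x(\rho u^2)=-\p_xp(\rho)+\p_x(\mu(\rho)\p_xu)+\rho\,\p_t\xi,\label{mom}\\
&u|_{x=0}=u|_{x=1}=0.\label{bc}
\end{align}
The constitutive laws are
\begin{equation}\label{eos}
p(\rho)=c_p\rho^\gamma,\qquad \mu(\rho)=c_\mu\rho^\alpha,\qquad c_p,c_\mu>0,\quad 0\le\alpha\le1,\quad \gamma\ge\max\{1,2\alpha\},
\end{equation}
and the force is the time derivative of
\[
\xi(x,t)=\sum_{j=1}^d e_j(x)W^j(t).
\]
Here the $W^j$ are independent Brownian motions and the profiles $e_j$ are smooth, odd and $2$-periodic. Two models are of particular interest:
\begin{itemize}
\item the compressible Navier-Stokes equations with constant viscosity, $\alpha=0$ and $\gamma\ge1$;
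\item the viscous shallow water equations \cite{GP}, $\alpha=1$ and $\gamma=2$, in which $\rho$ is the height of the surface.
\end{itemize}
We denote by $\cS$ the set of states $U=(\rho,u)$ with $\rho>0$ and $\int_0^1\rho\,\de x=1$, such that the even $2$-periodic extension of $\rho$ and the odd $2$-periodic extension of $u$ are smooth. It carries the $C^\infty$ topology. Thus our solutions are periodic solutions with a reflection symmetry.

For deterministic forces, global regularity for $\alpha\le1$ is the subject of \cite{KS,MV,H,CDNP}. Constantin, Drivas, Nguyen and Pasqualotto also bounded the long time average of the maximal density, for gradient forces and a range of exponents which includes shallow water \cite[Theorem 1.8]{CDNP}. Their bound leaves open whether such averages converge, whether they remember the initial data, and whether sustained stirring eventually dries out part of the domain. We answer these questions for random stirring.

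There are two theorems. The first requires no further assumption on the force.

\begin{theo}\label{th1}
Assume \eqref{eos}. For every initial state in $\cS$, the system \eqref{mass}--\eqref{bc} has a unique global solution $U_t\in\cS$. The resulting Markov process has an invariant probability measure $\nu$ on $\cS$, and
\begin{equation}\label{mom-nu}
\int_\cS\big(\|\rho\|_{L^\infty}^{\gamma+\alpha}+\|\log\rho\|_{L^\infty}^q\big)\,\de\nu<\infty\qquad\forall q\ge1.
\end{equation}
\end{theo}

An invariant measure was constructed by Coti Zelati, Glatt-Holtz and Trivisa \cite{CGT} for constant viscosity and $\gamma=1$. They point out that the case $\gamma>1$ is open. The difficulty is that the dissipation which controls the density then degenerates at vacuum. Stationary weak solutions, without information on vacuum or on uniqueness, have been constructed for the three dimensional Navier-Stokes system \cite{BFHM} and for the damped Euler system \cite{KTT}.

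The second theorem is our main result. It uses the following condition.
\begin{itemize}
\item[(H)] The smallest linear space which contains $e_1,\dots,e_d$ and is invariant under the maps $g\mapsto\p_x(e_jg)$, $j=1,\dots,d$, is dense in $L^2(0,1)$.
\end{itemize}
Condition (H) holds as soon as one profile is a nonzero multiple of $\sin\pi x$, because
\[
\p_x(\sin\pi x\,\sin n\pi x)=\tfrac\pi2\big((n+1)\sin(n+1)\pi x-(n-1)\sin(n-1)\pi x\big).
\]
One scalar Brownian motion is therefore enough.

\begin{theo}\label{th2}
Assume \eqref{eos} and {\rm(H)}. Then $\nu$ is the only invariant probability measure on $\cS$. Let $F:\cS\to\mathbb R$ be bounded and continuous for the topology of $C[0,1]\times L^2(0,1)$. For every initial state in $\cS$,
\begin{equation}\label{conv}
\lim_{t\to\infty}\Ex F(U_t)=\int F\,\de\nu,\qquad
\lim_{T\to\infty}\frac1T\int_0^TF(U_t)\,\de t=\int F\,\de\nu\quad\text{a.s.}
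\end{equation}
The first limit is uniform over initial states with bounded energy and Bresch-Desjardins entropy. The second also holds for $F=\|\rho\|_{L^\infty}$.
\end{theo}

Neither the strength of the force nor the viscosity $c_\mu>0$ is restricted. For shallow water stirred in its lowest mode, the theorem says that the time averaged maximal height converges almost surely, to a number which is the same for all initial states.

\begin{rema}
Uniqueness of the invariant measure was conjectured in \cite{CGT} for $\alpha=0$, $\gamma=1$. Theorem \ref{th2} proves the conjecture for forces satisfying (H); see Remark \ref{rough} for the phase space used there. We know of no earlier uniqueness theorem for these equations.
\end{rema}

\begin{rema}
We obtain no rate in \eqref{conv}. We also do not decide uniqueness when (H) fails. This happens for the single profile $\sin2\pi x$, which preserves the symmetry about the midpoint.
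\end{rema}

The proofs begin with the active potential of \cite{CDNP},
\[
w=\mu(\rho)\p_xu-p(\rho).
\]
A virial identity shows that, along \emph{every} particle path, the long time mean of $-w$ is bounded below by a positive constant. Its deterministic form goes back to Kazhikhov and Shelukhin \cite{KS}. We draw two consequences from it. First, it can be used as a weight in the Bresch-Desjardins entropy \cite{BD} to produce a Lyapunov function, in spite of the degeneracy at vacuum. Second, although the density is never smoothed, the linearized flow is the sum of a compact operator and of a multiplication operator which contracts on average.

The compact part is then cancelled by a small shift of the noise. This is the strategy of Hairer and Mattingly \cite{HM} for incompressible flow. We use the quadratic variation argument of Mattingly and Pardoux \cite{MP}, a blockwise shift in the spirit of Kuksin, Nersesyan and Shirikyan \cite{KNS}, and equicontinuity at an accessible point as in \cite{LS}. A splitting into contracting and compact parts was used for damped wave equations in \cite{LWXZZ}. Our version of the argument needs only the integrability of the logarithm of the Jacobian, which matters because the Jacobian is very large near vacuum.

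\section{A priori estimates: energy and Bresch-Desjardins entropy}

We take $c_p=c_\mu=1$. Other values change only the constants. Let $y=\int_0^x\rho$ be the mass coordinate and let $x(y,t)$ be its inverse. Unless we say otherwise, time derivatives are taken at fixed $y$, norms are taken in $y$, and $\int$ means $\int_0^1\de y$. The functions $e_j$, $\xi$, $\xi_x$ are evaluated at $x(y,t)$, and $u_x=\rho u_y$. Set
\[
v=x_y=\frac1\rho,\quad \ell=\log\rho,\quad a=\rho^{1+\alpha},\quad \Theta=\int_1^\rho s^{\alpha-1}\de s,\quad k=\frac{\de p}{\de\Theta}=\gamma\rho^{\gamma-\alpha},\quad X=u+\Theta_y.
\]
Then $\int v=1$, $x_t=u$, and
\begin{equation}\label{w}
w=au_y-p=-\Theta_t-p.
\end{equation}
The velocity $u$ and the effective velocity $X$ obey
\begin{equation}\label{sde}
\de u=w_y\,\de t+\sum_je_j\,\de W^j,\qquad \de X=-k(X-u)\,\de t+\sum_je_j\,\de W^j.
\end{equation}
For $\tu=u-\xi$ and $\tilde X=X-\xi$ this reads
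\begin{equation}\label{path}
\tu_t=w_y-u\xi_x,\qquad \tilde X_t=-k(X-u)-u\xi_x,
\end{equation}
which makes sense for each continuous path $W$. On a time interval starting at $t_0$ we may, and usually do, replace $W$ by $W-W(t_0)$.

Let $\Omega_T$ be the closure in $C^{1/3}([0,T];\mathbb R^d)$ of the smooth paths vanishing at $0$. It is separable, and the Wiener measure $\Pp$ is a measure of full support on it.

\begin{prop}\label{wp}
For $U\in\cS$ and $W=\omega\in\Omega_T$ there is a unique solution with $\rho>0$ and $(v,\tu)\in C^1([0,T];C^\infty)$. It depends continuously on $(U,\omega)\in\cS\times\Omega_T$ as an element of $C([0,T];\cS)$.
\end{prop}

This is proved in Appendix \ref{app}, using only deterministic estimates. It gives a Feller, strong Markov process on $\cS$, whose semigroup we denote by $P_t$.

Let $\Pi(v)=\int_1^v(1-s^{-\gamma})\,\de s\ge0$, and define
\begin{align*}
E&=1+\int\big(\tfrac12u^2+\Pi\big),& \cE&=E+\int\big(\tfrac12X^2+\Pi\big),& Q&=\int(u^2+pv),\\
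D&=\int au_y^2,& \cD&=D+\int k(X-u)^2.
\end{align*}
Since $\rho=1$ at some point and $\Theta_y=X-u$, we have
\begin{equation}\label{el1}
\|\Theta\|_\infty+\|\mu\|_\infty\le C\cE^{1/2},\qquad \|\rho^{\frac{\gamma+\alpha}2}-1\|_\infty\le C\cD^{1/2},\qquad \|p\|_\infty+\|k\|_\infty\le C(1+\cD).
\end{equation}
Jensen's inequality, together with $pv\le C(1+\Pi)$ and $\Pi\le v+p$, gives
\begin{equation}\label{el2}
1\le Q\le CE,\qquad E\le C(Q+\cD).
\end{equation}

\begin{lemm}\label{bal}
1. If $W$ is a Brownian motion, then
\begin{align}
\de E&=\Big(-D+\tfrac12\sum_j\int e_j^2\Big)\de t+\sum_j\Big(\int ue_j\Big)\de W^j,\label{dE}\\
\de\cE&=\Big(-\cD+\sum_j\int e_j^2\Big)\de t+\sum_j\Big(\int(u+X)e_j\Big)\de W^j.\label{dEE}
\end{align}
2. Let $\tilde\cE$ be defined as $\cE$, with $\tu,\tilde X$ in place of $u,X$. For every path $W$,
\begin{equation}\label{pathE}
\frac{\de}{\de t}\tilde\cE+\frac12\cD\le C(|W|+|W|^2)\tilde\cE.
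\end{equation}
\end{lemm}

\begin{proof}
We have $\frac{\de}{\de t}\int\Pi=\int up_y$ and $p_y=k(X-u)$, so part 1 is It\^o's formula for \eqref{sde}. In the same way, \eqref{path} gives
\[
\frac{\de}{\de t}\tilde\cE+\cD=\int\big(\mu u_y-2pv-(\tu+\tilde X)u\big)\xi_x.
\]
Because $\alpha\le1$, we have $\int\mu v\le1$ and hence $\int\mu|u_y|\le D^{1/2}$. This and \eqref{el2} yield \eqref{pathE}.
\end{proof}

\section{The active potential}

Let $\beta(v)=v^{1-\alpha}/(1-\alpha)$ if $\alpha<1$ and $\beta(v)=\log v$ if $\alpha=1$. Define
\[
K(y,y')=x(y')-\mathbf 1_{y'>y},\qquad \Gamma(y)=\Theta(y)+\int K(y,y')u(y')\,\de y'+\int\beta(v).
\]

\begin{lemm}\label{gam}
We have $\|\Gamma\|_\infty\le C\cE^{1/2}$ and
\begin{equation}\label{dG}
\de\Gamma=(Q-p)\,\de t+\de N,\qquad \de N=\sum_jn_j\,\de W^j,\qquad \|n_j\|_{W^{1,\infty}}\le C.
\end{equation}
\end{lemm}

\begin{proof}
The bound follows from $|K|\le1$, $\int v=1$ and \eqref{el1}. Integrating by parts,
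\[
\int K(y,y')w_{y'}\,\de y'=w(y)-\int vw=w(y)-\frac{\de}{\de t}\int\beta(v)+\int pv.
\]
Since $K_t=u(y')$, equations \eqref{w} and \eqref{sde} give \eqref{dG} with $n_j(y)=\int K(y,y')e_j\,\de y'$. Note that $\p_yn_j=e_j$.
\end{proof}

The point of \eqref{dG} is that $Q\ge1$, whatever the state of the fluid. Thus $\Gamma$ increases on average where the pressure is small, which is exactly where $\cD$ fails to control $X$.

\begin{prop}\label{lyap}
There is a functional $V$ with $\frac12\cE\le V\le2\cE$ such that
\begin{equation}\label{dV}
\de V=\cL V\,\de t+\sigma V\cdot\de W,\qquad \cL V\le C-c\,\cE^{1/10},\qquad |\sigma V|\le C\cE^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
We write $\cL G$ and $\sigma G$ for the drift and the diffusion coefficient of a functional $G$. Set
\[
G_1=\int\Gamma,\qquad G_2=\int X^2\Gamma,\qquad H=E^{3/2}+\cE^{9/10},\qquad V=\cE-\eps\Big(G_1+\frac{G_2}H\Big).
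\]
We have $|G_1|\le C\cE^{1/2}$ and $|G_2|\le C\cE^{3/2}\le CH^{5/3}$. In particular $|G_2|/H\le C\cE^{3/5}$, so $V$ is comparable to $\cE$ for small $\eps$. By \eqref{dG} and \eqref{el1},
\[
\cL G_1\ge Q-C(1+\cD),\qquad |\sigma G_1|\le C.
\]
By \eqref{sde} and \eqref{dG}, $|\sigma G_2|\le C\cE\le CH^{10/9}$ and
\[
\cL G_2\ge Q\int X^2-\int pX^2-C\cE^{1/2}\int k|X||X-u|-C\cE^{1/2}.
\]
We write $X=(X-u)+u$ and use $p\le\mu k$ and \eqref{el1} to find
\[
\int pX^2\le C\cE^{1/2}\cD+C(1+\cD)E,\qquad \int k|X||X-u|\le C(1+\cD)E^{1/2}.
\]
Since $(E\cE)^{1/2}\le E^{3/2}+\cE^{3/4}\le H$, it follows that $\cL G_2\ge Q\int X^2-C(1+\cD)H$.

Lemma \ref{bal} gives $|\cL H|\le CH^{1/3}(1+\cD)$ and $|\sigma H|\le CH^{2/3}$. Therefore
\[
\cL\frac{G_2}H=\frac{\cL G_2}H-\frac{G_2\cL H}{H^2}-\frac{\sigma G_2\cdot\sigma H}{H^2}+\frac{G_2|\sigma H|^2}{H^3}\ge\frac QH\int X^2-C(1+\cD),
\]
and $|\sigma(G_2/H)|\le C\cE^{3/10}$. For small $\eps$ we arrive at
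\[
\cL V\le C-\frac12\cD-\eps Q-\frac\eps H\int X^2.
\]
If $E\ge\cE^{3/5}$, the claim follows from \eqref{el2}. Otherwise $H\le2\cE^{9/10}$, and $\int X^2\ge\cE$ once $\cE$ is large.
\end{proof}

From here to the end of Section \ref{s4} we consider the solution which starts from the state of rest $U_*=(1,0)$. We extend it to negative times by $U_*$, with $W=0$. Let $I_n=[n,n+1]$. We call a sequence of random variables $Z_n\ge1$ \emph{moderate} if
\[
\sup_{N\ge1}\frac1N\sum_{n<N}\Ex Z_n^q<\infty\qquad\forall q\ge1.
\]
The symbol $Z_n$ will stand for moderate sequences which may change from line to line. Sums, products and shifts of moderate sequences are moderate. So is
\begin{equation}\label{max}
\sup_{0\le j\le n}(1+j)^{-\eps}Z_{n-j}\qquad(\eps>0),
\end{equation}
because its $q$-th power is at most $\sum_j(1+j)^{-\eps q}Z_{n-j}^q$ and we may take $q>1/\eps$.

\begin{lemm}\label{damp}
We have $\sup_{I_n}\cE+\int_{I_n}\cD\,\de t\le Z_n$, and
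\begin{equation}\label{kk}
\inf_y\int_s^tk(y,r)\,\de r\ge\sqrt{t-s}-Z_n\qquad\text{for all }0\le s\le t,\quad t\in I_n.
\end{equation}
\end{lemm}

\begin{proof}
By \eqref{dV}, $\cL(V^{q+1})\le C_q-c_q\cE^q$. Localization and Fatou's lemma give $\int_0^N\Ex\cE^q\,\de t\le C_qN$. For $s\in I_{n-1}$, the Burkholder inequality applied to \eqref{dEE} bounds the $q$-th moment of $\sup_{I_n}\cE+\int_{I_n}\cD\,\de t$ by $C_q\Ex\cE(s)^q$. Averaging in $s$ proves the first claim. By \eqref{max}, it implies
\[
\cE(r)^{1/2}\le Z_n(1+t-r)^{1/4}\qquad(0\le r\le t).
\]
The martingale $N$ takes values in $H^1$ and has bounded diffusion coefficients. Its oscillation on $[n+1-2^i,n+1]$ thus has $q$-th moment at most $C_q2^{iq/2}$. Summing over $i$, we get $\|N_t-N_s\|_\infty\le Z_n(1+t-s)^{3/4}$. Now \eqref{dG} and $Q\ge1$ give, for every $y$,
\[
\int_s^tp\,\de r\ge(t-s)-Z_n(1+t-s)^{3/4}.
\]
On $[s,t]$ we have $k\ge p/\mu$ and $\mu\le Z_n(1+t-s)^{1/4}$. Hence $\int_s^tk\,\de r\ge\sqrt{t-s}$ when $t-s\ge CZ_n^4$. For smaller $t-s$, \eqref{kk} holds with $CZ_n^2$ in place of $Z_n$, since $k\ge0$.
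\end{proof}

\section{Proof of Theorem \ref{th1}}\label{s4}

Solving the equation for $X$ on $I_n$, we write
\begin{equation}\label{Y}
X(t)=e^{-\int_n^tk}X(n)+Y_n(t),\qquad Y_n(t)=\xi+\int_n^te^{-\int_s^tk}(k\tu-u\xi_x)\,\de s,
\end{equation}
where $W$ is centered at time $n$. Since $X(0)=0$, iteration gives
\begin{equation}\label{iter}
X(t)=Y_n(t)+\sum_{j=1}^ne^{-\int_{n-j+1}^tk}\,Y_{n-j}(n-j+1),\qquad t\in I_n.
\end{equation}
If $\alpha=0$, then $\sup_{I_n}\|\ell\|_\infty\le Z_n$ by \eqref{el1}. For degenerate viscosities this needs an argument.

\begin{lemm}\label{inf}
If $\alpha>0$, then
\[
\sup_{I_n}\big(\|X\|_\infty+\|u\|_\infty+\|\ell\|_\infty\big)+\int_{I_n}\|u_x\|_\infty^2\,\de t\le Z_n.
\]
\end{lemm}

\begin{proof}
Let $A_n=1+\sup_{I_n}\|X\|_\infty$ and $B_n=1+\sup_{I_n}\|u\|_\infty$. By \eqref{el1}, $\sup_{I_n}\|\rho\|_\infty\le Z_n$.

{\bf Step 1.} As in \cite[Section 5]{CDNP}, the assumption $\gamma\ge2\alpha$ gives
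\begin{equation}\label{ku}
\|ku\|_\infty\le\int k|u_y|+C\int\rho^{\gamma-2\alpha}|X-u||u|\le C\|\rho\|_\infty^{2\gamma}(D^{1/2}+\cE).
\end{equation}
Let
\[
m(y,t)=\xi-\int_n^tu\xi_x\,\de s=\sum_j\int_n^te_j\,\de W^j.
\]
Cut $[n,t]$ into at most $2B_n$ intervals of length at most $1/B_n$, and center $W$ on each of them. Each interval contributes at most $C[W]B_n^{-1/3}$ to $m$, where $[W]$ is the $C^{1/3}(I_n)$ seminorm. Hence $|m|\le C[W]B_n^{2/3}$.

We have $Y_n(t)=\int_n^te^{-\int_s^tk}(ku\,\de s+\de m)$, and the weight is monotone in $s$ with values in $[0,1]$. An integration by parts yields
\begin{equation}\label{Yb}
\sup_{I_n}\|Y_n\|_\infty\le\int_{I_n}\|ku\|_\infty\,\de t+C[W]B_n^{2/3}\le Z_nB_n^{2/3}.
\end{equation}

{\bf Step 2.} In Eulerian coordinates $X-u=\rho^{\alpha-2}\rho_x$, and
\begin{equation}\label{eul}
\p_t\tu=\rho^{\alpha-1}u_{xx}-\big((1+\alpha)u-\alpha X\big)u_x-k(X-u).
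\end{equation}
Work on $[t_0,n+1]$ with $t_0=n-1$. Let $A=A_{n-1}+A_n$, let $b=\sup_t\|\xi\|_{C^2}$, and consider
\[
\bar u=\xi+b\Big(1+2x-\frac{x^2}2\Big)+A+\frac x{t-t_0}+\int_{t_0}^t\|k(X-u)\|_\infty\,\de s.
\]
Then $\bar u\ge A+\frac x{t-t_0}$, $\bar u_x\ge\frac1{t-t_0}$ and $\bar u_{xx}\le0$. Moreover, $u\le\bar u$ at the walls and for $t$ close to $t_0$.

At a positive maximum of $u-\bar u$ we have $u_x=\bar u_x$, $u_{xx}\le0$ and $(1+\alpha)u-\alpha X\ge\frac x{t-t_0}$. By \eqref{eul}, $\p_t(u-\bar u)\le0$ there. Thus $u\le\bar u$. The reflection $x\mapsto1-x$ gives the corresponding lower bound. Using \eqref{ku}, we obtain
\begin{equation}\label{Bb}
B_n\le Z_n(A_{n-1}+A_n).
\end{equation}

{\bf Step 3.} Let $A_n^*=\sup_{0\le j\le n}A_{n-j}/(1+j)$. By \eqref{Yb}, \eqref{Bb} and \eqref{max},
\[
\|Y_{n-j}\|_\infty\le Z_n(1+j)^2(A_n^*)^{2/3}.
\]
By \eqref{kk}, the exponentials in \eqref{iter} are at most $\min\{1,e^{Z_n-\sqrt{j-1}}\}\le CZ_n^8(1+j)^{-4}$. Hence $A_n\le Z_n(A_n^*)^{2/3}$. Since $A^*_{n-j}\le(1+j)A_n^*$, this implies
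\[
A_n^*\le(A_n^*)^{2/3}\sup_{0\le j\le n}(1+j)^{-1/3}Z_{n-j}.
\]
So $A_n$ and $B_n$ are moderate. If $\alpha<1$, then $\p_x\rho^{\alpha-1}=(\alpha-1)(X-u)$, and if $\alpha=1$, then $\p_x\ell=X-u$. In both cases, on $I_n$,
\begin{equation}\label{diff}
\|\ell\|_\infty\le Z_n,\qquad Z_n^{-1}\le\rho^{\alpha-1}\le Z_n.
\end{equation}

{\bf Step 4.} Multiply \eqref{eul} by $-\tu_{xx}$ and integrate in $x$. In Eulerian norms, $\|\tu_x\|_2^2\le Z_n\|\tu_{xx}\|_2$. Using \eqref{diff} and Young's inequality, we find on $[n-1,n+1]$
\[
\frac{\de}{\de t}\|\tu_x\|_2^2+Z_n^{-1}\|\tu_{xx}\|_2^2\le Z_n.
\]
The damping is quadratic in $\|\tu_x\|_2^2$, so $\|\tu_x(n)\|_2\le Z_n$ regardless of the value at time $n-1$. Integration over $I_n$ and the bound $\|u_x\|_\infty\le\|u_{xx}\|_2$ finish the proof.
\end{proof}

\begin{lemm}\label{high}
For every $s\in\mathbb N$ we have $\sup_{I_n}(\|\ell\|_{H^s}+\|u\|_{H^s})\le e^{Z_n}$.
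\end{lemm}

\begin{proof}
We work with the periodic extensions. Since $\ell_y=(X-u)/\mu$, the bound for $\ell$ holds when $s=1$. Assume that it holds for some $s\ge1$. The first equation in \eqref{path} is
\begin{equation}\label{par}
\tu_t=(a\tu_y+\mu\xi_x-p)_y-(\tu+\xi)\xi_x.
\end{equation}
On $[n-1,n+1]$, the $H^s$ norms of $a$, $1/a$, $\mu$, $p$, $k$, $\xi$, $\xi_x$ and the $L^2$ norm of $\tu$ are at most $e^{Z_n}$. The commutator bound $\|[\p_y^s,a]\tu_y\|_2\le C\|a\|_{H^s}\|\tu\|_{H^{s+3/4}}$ and interpolation give
\begin{equation}\label{Hs}
\frac{\de}{\de t}\|\tu\|_{H^s}^2+e^{-Z_n}\|\tu\|_{H^{s+1}}^2\le e^{Z_n},\qquad \|\tu\|_{H^s}\le e^{Z_n}\|\tu\|_{H^{s+1}}^{\frac s{s+1}}.
\end{equation}
The damping is superlinear, so $\sup_{I_n}\|u\|_{H^s}\le e^{Z_n}$. Next,
\[
\big\|e^{-\int_r^tk}\big\|_{H^s}\le C\big\|e^{-\int_r^tk}\big\|_\infty\Big(1+\int_r^t\|k\|_{H^s}\Big)^s.
\]
By \eqref{Y}, $\sup_{I_n}\|Y_n\|_{H^s}\le e^{Z_n}$. Then \eqref{iter}, \eqref{kk} and \eqref{max} yield
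\[
\sup_{I_n}\|X\|_{H^s}\le\sum_{j\ge0}\exp\big(Z_n(1+j)^{1/4}-\sqrt j\big)\le\exp(CZ_n^2).
\]
Since $\Theta_y=X-u$, the bound for $\ell$ holds with $s+1$ in place of $s$.
\end{proof}

By Lemma \ref{high}, the measures $\frac1N\int_0^NP_t(U_*,\cdot)\,\de t$ are tight in $\cS$. Let $\nu$ be a limit point. It is invariant by the Feller property. Fatou's lemma, \eqref{el1} and Lemmas \ref{damp} and \ref{inf} give \eqref{mom-nu}, as well as $\int\cE\,\de\nu<\infty$. This proves Theorem \ref{th1}.

\section{The linearized flow}

Fix an integer $T\ge1$, and let $\Phi(U,\omega)$ be the state at time $T$. From now on we identify a state with the pair $(v,u)$ of functions of $y$. Differences of states belong to the Banach space
\[
\cX=\Big\{(\delta v,\delta u)\in C[0,1]\times L^2(0,1):\ \int\delta v=0\Big\},\qquad \|(\delta v,\delta u)\|=\|\delta v\|_\infty+\|\delta u\|_2.
\]
This norm induces on $\cS$ the topology used in Theorem \ref{th2}. We measure the size of the solution by
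\[
\cZ(U,\omega)=\|\omega\|+\sup_{[0,T]}(\cE+\|\ell\|_\infty)+\int_0^T\cD\,\de t
+\mathbf 1_{\alpha>0}\Big(\sup_{[0,T]}(\|X\|_\infty+\|u\|_\infty)+\int_0^T\|u_x\|_\infty^2\,\de t\Big).
\]
This function is continuous on $\cS\times\Omega_T$. By Lemmas \ref{damp} and \ref{inf} and Fatou's lemma,
\begin{equation}\label{Zint}
\cZ\in L^q(\nu\otimes\Pp)\qquad\forall q<\infty.
\end{equation}

\begin{lemm}\label{lip}
Let $\Lambda=\exp(C\cZ(U,\omega)^C)$, with $C=C(T)$ sufficiently large. Let $(U',\omega')\in\cS\times\Omega_T$ satisfy $\eta:=\|U'-U\|+\|\omega'-\omega\|\le1/\Lambda$. Then the two solutions obey
\[
\sup_{[0,T]}\big(\|U'_t-U_t\|+\|\ell'_t-\ell_t\|_\infty\big)\le\Lambda\eta.
\]
\end{lemm}

\begin{proof}
Write $\delta f=f'-f$ and $b=2+\|\omega\|$. We argue on the maximal time interval on which $\|\delta\ell\|_\infty\le1$. The final bound shows that this interval is $[0,T]$. Since $u_x=\rho\tu_y+\xi_x$, we have
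\[
\delta(u_x)=\rho'\delta\tu_y+f_1,\qquad \delta w=a'\delta\tu_y+\mu f_2,
\]
and
\begin{align*}
|f_1|+|f_2|&\le C(|u_x|+k+b)|\delta\ell|+Cb(|\delta x|+\eta),\\
|\delta(u\xi_x)|&\le Cb|\delta\tu|+Cb(b+|u|)(|\delta x|+\eta).
\end{align*}
The first equation in \eqref{path} gives
\begin{equation}\label{l2}
\frac{\de}{\de t}\|\delta\tu\|_2^2+\int a'|\delta\tu_y|^2\le C\int\mu vf_2^2+2\|\delta\tu\|_2\|\delta(u\xi_x)\|_2.
\end{equation}
The same equation can be written as $(\Theta_t+p)_y=-\tu_t-u\xi_x$. We integrate it in time and between two values of $y$. The function $\delta\Theta(t)$ vanishes somewhere, because $\int\delta v=0$. Therefore
\begin{equation}\label{linf}
\begin{aligned}
\|\delta\Theta(t)\|_\infty\le{}&2\|\delta\Theta(0)\|_\infty+\|\delta\tu(0)\|_2+\|\delta\tu(t)\|_2\\
&+C\int_0^t\big(\|k\|_\infty\|\delta\Theta\|_\infty+\|\delta(u\xi_x)\|_2\big)\,\de s.
\end{aligned}
\end{equation}

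{\bf Case $\alpha=0$.} Here $\Theta=\ell$. We have $\|\delta x\|_\infty\le C\|\delta\ell\|_\infty$ and, by \eqref{el1} and \eqref{el2}, $\int v(u_x^2+k^2)\le C(1+\cD)\cE$. Let
\[
\mathcal N(t)=\eta^2+\sup_{[0,t]}\big(\|\delta\tu\|_2^2+\|\delta\ell\|_\infty^2\big).
\]
Then \eqref{l2}, \eqref{linf} and the Cauchy-Schwarz inequality in time give
\[
\mathcal N(t)\le C\mathcal N(0)+C\cZ^C\int_0^t(1+\cD)\mathcal N\,\de s.
\]

{\bf Case $\alpha>0$.} The quantities $\rho$, $k$, $|u|$, $\mu v=\rho^{\alpha-1}$ and $1/(\mu v)$ are all at most $C\cZ^C$; see the derivation of \eqref{diff}. We add to \eqref{l2} the $L^2$ estimates for the equations $\p_t\delta\ell=-\delta(u_x)$ and $\p_t\delta x=\delta u$. The term $\int\rho'|\delta\tu_y||\delta\ell|$ is absorbed by the dissipation, at the cost of $C\int\rho^{1-\alpha}|\delta\ell|^2$. For
\[
\mathcal N=\eta^2+\|\delta\tu\|_2^2+\|\delta\ell\|_2^2+\|\delta x\|_2^2
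\]
we obtain
\[
\frac{\de}{\de t}\mathcal N\le C\cZ^C(1+\|u_x\|_\infty^2)\mathcal N.
\]
Once $\mathcal N$ is bounded, \eqref{linf} controls $\|\delta\Theta\|_\infty$.

In both cases we conclude with Gr\"onwall's lemma. Passing between $\delta v$, $\delta\ell$ and $\delta\Theta$ costs a factor $e^{C\|\ell\|_\infty}$, which is allowed because it enters only at the beginning and at the end of the argument.
\end{proof}

\begin{lemm}\label{comp}
Near each point of $\cS\times\Omega_T$, the map $\Phi$ is the restriction of a $C^1$ map defined on a neighborhood for the norm of $\cX\times\Omega_T$. Let $J=D_U\Phi$ and $\cA=D_\omega\Phi$. Then $\|J\|,\|\cA\|\le\Lambda$. Moreover, $J-M$ is compact on $\cX$, where
\begin{equation}\label{M}
M(\delta v,\delta u)=\Big(\lambda\,\delta v-\int\lambda\,\delta v,\ 0\Big),\qquad \lambda(y)=\frac{a(y,0)}{a(y,T)}\,e^{-\int_0^Tk(y,t)\,\de t}.
\end{equation}
\end{lemm}

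\begin{proof}
Let $\p_y^{-1}$ denote the primitive with mean zero. By \eqref{w} and \eqref{path},
\begin{equation}\label{Th}
\p_t(\Theta+\p_y^{-1}\tu)+p=-\int w-\p_y^{-1}(u\xi_x).
\end{equation}
Consider a time interval $[t_0,t_0+\tau]$, and a continuous function $v$ on $[t_0,t_0+\tau]\times[0,1]$ which is close to the reference solution. Set $x=\int_0^yv$, and solve the linear equation \eqref{par} for $\tu\in C_tL^2\cap L^2_tH^1_0$. Insert $v$ and $\tu$ in all terms of \eqref{Th} except $\Theta$, with $w=a\tu_y+\mu\xi_x-p$. Integration in time then gives a new $\Theta$, and so a new continuous $v$.

This map is smooth in $v$, in the data at $t_0$, and in $\omega$. The reference solution is smooth. By the energy estimate for \eqref{par}, the derivative of the map with respect to $v$ at the reference solution thus has norm $O(\sqrt\tau)$. For small $\tau$, the implicit function theorem gives a locally unique fixed point, which is a $C^1$ function of the data and of $\omega$. Finitely many such steps cover $[0,T]$. By Lemma \ref{lip}, solutions with nearby data in $\cS$ coincide with this fixed point. The same lemma bounds $J$ and $\cA$, since smooth variations are dense.

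Now let the initial variation range over the unit ball of $\cX$. The variation $\delta\tu$ is bounded in $C_tL^2\cap L^2_tH^1_0$, and $\vartheta=-a\,\delta v$ is bounded in the supremum norm. Linearizing \eqref{Th} gives
\[
\p_t(\vartheta+g_1)+k\vartheta=g_2,
\]
with $g_1$ bounded in $L^\infty_tH^1$ and $g_2$ bounded in $L^2_tH^1$. Hence $\vartheta(T)-e^{-\int_0^Tk}\vartheta(0)$ is bounded in $H^1$, and so relatively compact in $C[0,1]$.

For the velocity, we have $\delta\tu_t=(a\,\delta\tu_y+g_3)_y+g_4$ with $g_3,g_4$ bounded in $L^\infty_tL^2$. By the Aubin-Lions lemma, $\delta\tu$ ranges over a relatively compact subset of $L^2_tL^2$. The difference $z$ of two such variations satisfies
\[
\|z(T)\|_2^2\le\|z(s)\|_2^2+C(T-s).
\]
Averaging over $s$ near $T$ shows that $\delta\tu(T)$ is relatively compact in $L^2$. The same is true of $\delta u(T)=\delta\tu(T)+\xi_x\delta x(T)$, because $\delta x(T)$ is uniformly Lipschitz.
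\end{proof}

Fix an orthonormal basis $h_1,h_2,\dots$ of the Cameron-Martin space which consists of smooth paths. Let $\zeta_1,\zeta_2,\dots$ be the corresponding independent Gaussian coordinates of $\omega$.

\begin{lemm}\label{dense}
Assume {\rm(H)}. For every $U\in\cS$ and almost every $\omega$, the span of the vectors $\cA h_i$ is dense in $\cX$.
\end{lemm}

\begin{proof}
We use only that $W=\omega$ has quadratic covariations $[W^i,W^j]_t=\delta_{ij}t$ along dyadic partitions. It is convenient to pass to the Eulerian variations
\[
r=-(\rho\,\delta x)_x,\qquad z=\delta u-u_x\delta x,\qquad\text{where }\delta x=\int_0^y\delta v.
\]
At each time this is a bijection between smooth Lagrangian variations and smooth pairs $(r,z)$, with $r$ even and of mean zero and $z$ odd. The noise is additive in the Eulerian equation for $u$. The linearized equation is therefore
\[
\p_t(r,z)=L(t)(r,z)+\Big(0,\sum_j\dot h^je_j\Big),
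\]
where $h$ is the variation of $\omega$, and $L(t)$ is a differential operator whose coefficients are smooth in $x$ and continuous in $t$. In particular,
\begin{equation}\label{Lg}
L(t)(0,g)=\big(-(\rho g)_x,\ -(ug)_x+\rho^{-1}(\mu g_x)_x\big).
\end{equation}

Let $\phi\in\cX^*$ vanish on all the vectors $\cA h_i$. Define $\phi_s(r,z)$ by evolving the variation $(r,z)$ from time $s$ to time $T$, with $h=0$, and applying $\phi$. For $Y\in C^1([0,T];C^\infty)$, variation of constants gives
\begin{equation}\label{adj}
\frac{\de}{\de s}\phi_s(Y(s))=\phi_s\big(\p_sY-L(s)Y\big).
\end{equation}
Let $\mathcal G$ be the space of smooth odd functions $g$ such that $\phi_s(0,g)=0$ for all $s\in[0,T]$. Since $\phi(\cA h)=\sum_j\int_0^T\phi_s(0,e_j)\dot h^j\,\de s$, this space contains $e_1,\dots,e_d$.

If $g\in\mathcal G$, then \eqref{adj} shows that $\phi_s(L(s)(0,g))=0$. We insert $u=\tu+\sum_jW^je_j$ in \eqref{Lg} and find
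\[
\sum_jW^j(s)\,\phi_s\big(0,(e_jg)_x\big)=\phi_s\big(-(\rho g)_x,\ -(\tu g)_x+\rho^{-1}(\mu g_x)_x\big).
\]
The functions $\rho$ and $\tu$ are $C^1$ in time. By \eqref{adj}, so are the right side and the coefficients of the $W^j$. Taking quadratic variations, we get
\[
\sum_j\int_0^T\phi_s\big(0,(e_jg)_x\big)^2\,\de s=0.
\]
Thus $(e_jg)_x\in\mathcal G$, and by (H) the space $\mathcal G$ is dense in $L^2$. The functional $\phi_s(0,\cdot)$ is continuous on $L^2$, so it vanishes. Then \eqref{adj} and \eqref{Lg} give $\phi_s((\rho g)_x,0)=0$ for every smooth odd $g$. Every smooth even function of mean zero has the form $(\rho g)_x$. Hence $\phi_T=0$, and so $\phi=0$.
\end{proof}

\section{Proof of Theorem \ref{th2}}

In Step 1, expectations are taken with respect to $\nu\otimes\Pp$.

{\bf Step 1. A contracting shift of the noise.} Let
\[
\kappa_0=3\exp\Big(2\|\ell(0)\|_\infty+2\|\ell(T)\|_\infty-\min\Big\{\sqrt T,\ \inf_y\int_0^Tk\,\de t\Big\}\Big).
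\]
By \eqref{M}, $\|M\|<\kappa_0$. By \eqref{kk} and Fatou's lemma, $\Ex\big(\sqrt T-\inf_y\int_0^Tk\,\de t\big)_+$ is bounded independently of $T$. Using \eqref{mom-nu} and the invariance of $\nu$, we fix $T$ so large that $\Ex\log\kappa_0<0$. Both $\log\kappa_0$ and, by \eqref{Zint}, $\log\Lambda$ are integrable.

Compact operators on $\cX$ are norm limits of operators of finite rank. By Lemmas \ref{comp} and \ref{dense}, for almost every $(U,\omega)$ there is thus a bounded operator $R$, from $\cX$ to the span of finitely many $h_i$, such that
\[
\|J+\cA R\|<\kappa_0.
\]
By continuity, the same $R$ works in a neighborhood of $(U,\omega)$. Countably many such neighborhoods cover a set of full measure. We keep a large finite number of them, make them disjoint, and put $R=0$ outside. This gives $R(U,\omega)=\sum_i\chi_i(U,\omega)R_i$, a finite sum with indicator functions $\chi_i$. Since $\|J\|\le\Lambda$, dominated convergence shows that we can arrange
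\begin{equation}\label{neg}
\Ex\log\max\{\kappa_0,\|J+\cA R\|\}<0.
\end{equation}
Each $\chi_i$ is a limit in probability of functions of $(U,\zeta_1,\dots,\zeta_N)$, $N\to\infty$, which are bounded by $2$ and are smooth in $\zeta$ with bounded gradient. By dominated convergence again, \eqref{neg} persists when the $\chi_i$ are replaced by such functions. We make this replacement. We also take $N$ so large that the ranges of the $R_i$ lie in the span of $h_1,\dots,h_N$. Now $\|R\|\le C_0$ for a constant $C_0$.

For $0<r\le1/(1+C_0)$, let $\kappa(U,\omega)$ be the larger of $\kappa_0$ and
\[
\sup\Big\{\frac{\|\Phi(U',\omega+R(U,\omega)(U'-U))-\Phi(U,\omega)\|}{\|U'-U\|}:\ U'\in\cS,\ 0<\|U'-U\|\le\frac r\Lambda\Big\}.
\]
By Lemma \ref{lip}, the supremum is at most $(1+C_0)\Lambda$. By Lemma \ref{comp}, its limit as $r\to0$ is at most $\|J+\cA R\|$. We can therefore fix $r$ such that
\begin{equation}\label{neg2}
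\Ex\log\kappa<0.
\end{equation}

The shift changes the law of the noise very little. Indeed, for fixed $U$ and $\delta\in\cX$, the map $\omega\mapsto\omega+R(U,\omega)\delta$ acts only on $\zeta=(\zeta_1,\dots,\zeta_N)$. It has the form $\zeta\mapsto\zeta+g(\zeta)$, with $|g|+|\nabla g|\le C\|\delta\|$. The change of variables formula in $\mathbb R^N$ gives
\begin{equation}\label{tv}
\big\|\mathrm{Law}(\omega+R(U,\omega)\delta)-\Pp\big\|_{TV}\le C\|\delta\|.
\end{equation}

{\bf Step 2. Equicontinuity at one point.} Decompose $\nu$ into ergodic invariant measures for $P_T$. By \eqref{neg2}, there is a component $\nu_0$, carried by the support of $\nu$, for which $\log\Lambda$ and $\log\kappa$ are integrable and the mean of $\log\kappa$ is a negative number $-3c$.

Let $\omega_0,\omega_1,\dots$ be the increments of $W$ over consecutive intervals of length $T$. Write $\kappa_{(n)}$, $\Lambda_{(n)}$, $R_{(n)}$ for the values of $\kappa,\Lambda,R$ at $(U_{nT},\omega_n)$. By Birkhoff's theorem, for $\nu_0$-almost every initial state $U_0$ there is an almost surely finite random variable $C_1\ge1$ such that
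\begin{equation}\label{birk}
\prod_{j<n}\kappa_{(j)}\le C_1e^{-2cn},\qquad \Lambda_{(n)}\le C_1e^{cn}\qquad\forall n\ge0.
\end{equation}
Fix such a state $U_0$ in the support of $\nu$, and let $\eps>0$. Given $U'_0\in\cS$, define a second solution recursively. With $\delta_n=U'_{nT}-U_{nT}$, it is driven on the $n$-th interval by
\[
\omega_n'=\omega_n+\mathbf 1_{\{\|\delta_n\|\le\eps e^{-cn}\}}R_{(n)}\delta_n.
\]
By \eqref{tv}, the conditional law of $\omega_n'$ given the past is within $C\eps e^{-cn}$ of $\Pp$. Hence the law of the whole sequence $(\omega'_n)$ is within $C\eps$ of that of $(\omega_n)$ in total variation.

On the event $\{C_1^2\|\delta_0\|\le\min\{\eps,r\}\}$, induction and \eqref{birk} give
\[
\|\delta_n\|\le\|\delta_0\|\prod_{j<n}\kappa_{(j)}\le\min\{\eps e^{-cn},\,r/\Lambda_{(n)}\}.
\]
On this event Lemma \ref{lip} yields, for $nT\le t\le(n+1)T$,
\begin{equation}\label{close}
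\|U_t'-U_t\|+\|\ell_t'-\ell_t\|_\infty\le(1+C_0)C_1^2e^{-cn}\|\delta_0\|.
\end{equation}
The probability of the event tends to $1$ as $\|\delta_0\|\to0$. Since $\eps$ is arbitrary, every bounded function $F$ which is Lipschitz for $\|\cdot\|$ satisfies
\begin{equation}\label{eprop}
\lim_{\|U'_0-U_0\|\to0}\ \sup_{t\ge0}|P_tF(U_0')-P_tF(U_0)|=0.
\end{equation}

{\bf Step 3. All solutions approach this point.} Let $B\subset\cS$ be an open ball about $U_0$ for $\|\cdot\|$. Consider two solutions with arbitrary data $U,U'\in\cS$ and the same noise. Let $\tau$ be the first time at which both lie in $B$. We claim that
\begin{equation}\label{hit}
\Ex\tau\le C_B\big(\cE(U)+\cE(U')\big).
\end{equation}

We have $\nu(B)>0$. By the construction of $\nu$, there are a time $t_1$ and a path which takes $U_*$ into $B$ at time $t_1$. By Lemma \ref{lip}, there are then a $\|\cdot\|$-ball $B_*$ about $U_*$ and a set of paths of positive probability which take all of $B_*$ into $B$ at time $t_1$.

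By Proposition \ref{lyap}, the sum of the two Lyapunov functions has drift at most $-1$ outside a set of the form $\{\cE+\cE'\le R_0\}$. The pair thus reaches this set in a time whose mean is at most $2(\cE(U)+\cE(U'))$.

Suppose that the pair starts in this set. Given $t_2$, the event that $W$ stays sufficiently small on $[0,t_2]$ has positive probability. On this event \eqref{pathE} gives $\int_0^{t_2}(\cD+\cD')\,\de t\le CR_0$, so that $\cD+\cD'\le CR_0/t_2$ at some time. If $t_2$ is large, then \eqref{el1} and Poincar\'e's inequality show that both solutions lie in $B_*$ at that time.

Thus each visit to $\{\cE+\cE'\le R_0\}$ is followed, with probability bounded below, by a visit to $B\times B$ within time $t_1+t_2$. By \eqref{dEE}, the mean of $\cE+\cE'$ at the end of such an attempt is bounded. The strong Markov property gives \eqref{hit}.

{\bf Step 4. Conclusion.} Let $F$ be bounded and Lipschitz, and let $\eps>0$. By \eqref{eprop}, we may choose $B$ so that $P_sF$ has oscillation at most $\eps$ on $B$ for all $s\ge0$. By \eqref{hit} and the strong Markov property,
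\[
|P_tF(U)-P_tF(U')|\le\eps+\frac{2C_B\|F\|_\infty}t\big(\cE(U)+\cE(U')\big).
\]
We integrate in $U'$ against $\nu$. This shows that $P_tF(U)\to\int F\,\de\nu$, uniformly on sets where $\cE$ is bounded. Bounded Lipschitz functions determine weak convergence, so the first limit in \eqref{conv} follows. It implies that $\nu$ is the only invariant measure, both for the semigroup and for $P_T$. In particular $\nu_0=\nu$, and $\nu$ is ergodic.

Finally, let $F$ be bounded and Lipschitz, or let $F=\|\rho\|_\infty$. In both cases $F$ is integrable for $\nu$. Let $\mathfrak p(U)$ be the probability that the second limit in \eqref{conv} holds for the solution starting from $U$. By Birkhoff's theorem, we may choose $U_0$ in Step 2 with $\mathfrak p(U_0)=1$. Whenever \eqref{close} holds, the time averages of $F$ along the two solutions have the same limit. Step 2 therefore shows that $\mathfrak p(U'_0)\to1$ as $\|U_0'-U_0\|\to0$. By Step 3, every solution enters every ball about $U_0$ almost surely, so $\mathfrak p\equiv1$. Applying this to a countable family of Lipschitz functions which determines weak convergence, we obtain the result for all bounded continuous $F$. \qed

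\begin{rema}\label{rough}
If $\alpha=0$, then by \eqref{el1} and \eqref{pathE} the constant $\Lambda$ is bounded in terms of $\cE(U)$ and $\|\omega\|$. The flow then extends by continuity to all data with $\log\rho\in H^1$ and $u\in L^2$. Since the first limit in \eqref{conv} is uniform on sets of bounded $\cE$, it extends to these data as well. Thus $\nu$ is also the only invariant measure on the phase space of $H^1$ states used in \cite{CGT}.
\end{rema}

\appendix

\section{Global well-posedness}\label{app}

\begin{proof}[Proof of Proposition \ref{wp}]
Suppose first that $\omega$ is smooth. We use \cite[Proposition B.1]{CDNP}. It states that periodic $H^s$ data with positive density and a force in $L^2_tH^{s-1}$ give a unique local $H^s$ solution, on a time interval which depends only on the $H^s$ norm of the data, the minimum of the density, and the force. By uniqueness, the solution keeps the reflection symmetry.

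We claim that on $[0,T]$ all Sobolev norms of $\ell$ and $u$ are bounded in terms of $T$, finitely many Sobolev norms of their initial values, and the norm of $\omega$ in $\Omega_T$. First, \eqref{pathE} bounds $\cE$ and $\int_0^T\cD\,\de t$. If $\alpha=0$, this bounds $\|\ell\|_\infty$.

If $\alpha>0$, it bounds $\|\rho\|_\infty$, and we repeat Steps 1 and 2 of the proof of Lemma \ref{inf} on an interval $[0,t]$. In the barrier, we replace $x/(t-t_0)$ by $\|u(0)\|_\infty$. For $A=1+\sup_{[0,t]}\|X\|_\infty$ and $B=1+\sup_{[0,t]}\|u\|_\infty$, these steps give
\[
A\le C B^{2/3},\qquad B\le CA,
\]
where $C$ now depends on the quantities listed in the claim. This bounds $A$ and $B$, and then $\|\ell\|_\infty$ as in \eqref{diff}.

The higher norms follow by the induction in Lemma \ref{high}. We integrate \eqref{Hs} from the initial time, and in \eqref{Y} we use only that $k\ge0$. This proves the claim, so the solution exists on $[0,T]$.

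For general $\omega\in\Omega_T$, we approximate by smooth paths. The bounds are uniform, and by the equations they also control the time derivatives of $(v,\tu)$ in every Sobolev space. The Arzel\`a-Ascoli theorem gives a solution in the stated class. The proof of Lemma \ref{lip} is deterministic. It gives uniqueness, and continuous dependence for the norm of $\cX$. Interpolation with the higher bounds gives continuous dependence in $\cS$.
\end{proof}

\end{document}
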